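\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill$\square$\medskip}

\title{Transport operators with degenerate monotone dissipation:\\ a nonlinear H\"ormander theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

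\begin{document}
\maketitle

\section*{Abstract}
Anti-selfdual Lagrangians provide weak solutions of $-Au\in\partial\varphi(u)$ when $A$ is a transport operator and $\varphi$ is a convex potential. We show that these solutions are smooth even when $\varphi$ controls only a few directional derivatives. More generally, let $X_0,X_1,\dots,X_m$ be arbitrary smooth vector fields satisfying H\"ormander's bracket condition, in which the drift $X_0$ may take part. We prove that every bounded weak solution of $X_0u=\sum_iX_i\,a_i(x,u,Xu)+b(x,u,Xu)$ is $C^\infty$, provided $a$ and $b$ are smooth, $a$ is uniformly monotone in $Xu=(X_1u,\dots,X_mu)$, and the natural growth conditions hold. No group structure and no bound on the step are assumed. This extends the solution of Hilbert's nineteenth problem to the full class of H\"ormander operators. The associated nonlinear semigroups on the torus map $L^2$ into $C^\infty$ and contract exponentially.

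\tableofcontents

\section{Introduction}
Building on \cite{G}, Ghoussoub and Tzou \cite{GT} solved equations of the form
\begin{equation}\label{abstract}
-Au\in\partial\varphi(u)\qquad\hbox{and}\qquad -\dot u(t)-Au(t)\in\partial\varphi(u(t)),
\end{equation}
with $A$ unbounded and skew-adjoint and $\varphi$ convex, by minimizing functionals such as $I(u)=\varphi(u)+\varphi^*(-Au)$. In their examples $A$ is a transport operator, and $\varphi$ is at one of two extremes. Either it controls the whole gradient, and the transport is a lower order term. Or it contains no derivative, and no smoothing can be expected.

Between these extremes lie the equations in which the dissipation acts only along some vector fields $X_1,\dots,X_m$, while a transport field $X_0$ carries its effect to the other directions. With $Xu=(X_1u,\dots,X_mu)$ and $\varphi(u)=\int j(x,u,Xu)\,dx$, both problems in (\ref{abstract}) take the form
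\begin{equation}\label{main}
X_0u=\sum_{i=1}^mX_i\big[a_i(x,u,Xu)\big]+b(x,u,Xu)\qquad\hbox{on }\Omega\subset\R^n,
\end{equation}
where a time derivative is counted as part of $X_0$. The variational method gives only $u,Xu\in L^2$. The question is whether such a solution is classical.

Two cases are well known. If the equation is linear, H\"ormander's theorem \cite{H} gives $u\in C^\infty$ under the condition
\begin{equation}\tag{H}
X_0,X_1,\dots,X_m\hbox{ and their iterated brackets span }\R^n\hbox{ at every point.}
\end{equation}
If the equation is nonlinear and $X_1,\dots,X_m$ already span $\R^n$, this is Hilbert's nineteenth problem, solved by De Giorgi and Nash and, under natural growth conditions, by Ladyzhenskaya and Ural'tseva \cite{LU}. Our main result, Theorem \ref{T}, covers both:

\medskip
\noindent{\it Assume {\rm(H)}. If $a$ and $b$ are smooth, $a$ is uniformly monotone in $Xu$, and the natural growth conditions hold, then every locally bounded weak solution of {\rm(\ref{main})} is $C^\infty$.}
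\medskip

It applies to kinetic equations with a nonlinear flux,
\[
\partial_tu+v\cdot\nabla_xu=\dv_v a(t,x,v,u,\nabla_vu)+b(t,x,v,u,\nabla_vu),
\]
and equally to stationary equations which have no direction of time, such as
\begin{equation}\label{example}
\cos x_3\,\partial_1u+\sin x_3\,\partial_2u+u=\partial_3\,a(\partial_3u)+f .
\end{equation}

We recall the closest earlier work. Without drift, H\"older continuity of $u$ is classical \cite{CDG}. Xu \cite{X} obtained smoothness of solutions that are already sufficiently regular, and Xu and Zuily \cite{XZ} treated fluxes which are linear in $Xu$. For nonlinear fluxes, continuity of $Xu$ was proved by Capogna on Heisenberg and Carnot groups \cite{C1,C2}, and by Citti and Mukherjee \cite{CM} for vector fields of step two. With a drift, the De Giorgi--Nash--Moser theory was developed for Kolmogorov operators by Pascucci and Polidoro \cite{PP}, Wang and Zhang \cite{WZ}, and Golse, Imbert, Mouhot and Vasseur \cite{GIMV}. Dietert and Hirsch \cite{DH} put it in a general hypoelliptic framework. Garain and Nystr\"om \cite{GN} obtained H\"older continuity of $u$ for nonlinear Kolmogorov equations. Linear Schauder estimates with drift are in \cite{BZ}, but the linearization of (\ref{main}) has H\"older coefficients only once $Xu$ is known to be H\"older continuous. We know of no earlier result which gives this, or smoothness, for (\ref{main}) with a drift under (H) alone.

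The classical proof differentiates the equation. Here this produces commutators which the energy does not control, so we never differentiate (\ref{main}). Instead we lift it and blow it up. Monotonicity lets us pass to the limit in the flux, and the limit is a translation invariant equation on a nilpotent group. That equation can be differentiated along right-invariant fields. Its regularity is then carried back to $u$, to every order, by the compactness method of Caffarelli \cite{Caf}, used in its small perturbation form \cite{S} beyond the first order.

Section 2 contains the linear tools, including the Lax--Milgram theorem of \cite{GT}. Section 3 proves the oscillation estimate that we need, in a form stable under perturbation of the vector fields, and treats the equation on the group. It adapts ideas of \cite{PP,WZ,GIMV,DH}. The main theorem is proved in Section 4 and applied to (\ref{abstract}) in Section 5. We do not treat boundary regularity, or degenerate fluxes such as that of the $p$-Laplacian.

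\section{Transport operators and the bracket condition}
A {\it system} on an open set is a family $\bX=(X_0,\dots,X_m)$ of smooth real vector fields, with $m\geq1$. We write $\dv_XG=\sum_{i=1}^mX_iG_i$, and $X_i^*=-X_i-\dv X_i$ for the formal adjoint. Note that $\dv_X$ annihilates constants. Whenever we write
\begin{equation}\label{weak}
X_0u=\dv_XG+g,
\end{equation}
we mean that $u,Xu,G\in L^2_{\rm loc}$, that $g\in L^1_{\rm loc}$, and that the identity holds in distributions. This also defines weak solutions of (\ref{main}). Systems carry the topology of locally uniform convergence of all derivatives. Suprema and oscillations are essential ones.

\subsection{The transport operator on the energy space}
\begin{lemma}\label{chain}
If {\rm(\ref{weak})} holds and $\Phi\in C^2(\R)$ has bounded first and second derivatives, then
\[
X_0\Phi(u)=\dv_X(\Phi'(u)G)-\Phi''(u)\,G\cdot Xu+\Phi'(u)g .
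\]
\end{lemma}
\pf Denote mollification by a subscript $\eps$. By Friedrichs' lemma, $Z(f_\eps)-(Zf)_\eps\to0$ in $L^2_{\rm loc}$ for every smooth vector field $Z$ and $f\in L^2_{\rm loc}$. Hence
\begin{equation}\label{fried}
Xu_\eps\to Xu\quad\hbox{and}\quad X_0u_\eps-\dv_XG_\eps-g_\eps\to0\qquad\hbox{in }L^2_{\rm loc}.
\end{equation}
Apply the classical chain rule to $u_\eps$ and pass to the limit. \eop

Suppose now that the fields are compactly supported in $\R^N$, or that they live on a torus. Let $\cH=\{u\in L^2;\,Xu\in L^2\}$. Test functions are dense in $\cH$ by Friedrichs' lemma, and $\cH^*$ consists of the distributions $\dv_XG+g$ with $G,g\in L^2$.

\begin{lemma}\label{skew}
The operator $A=X_0+\frac12\dv X_0$, with domain $D(A)=\{u\in\cH;\,Au\in\cH^*\}$, is skew-adjoint from $\cH$ to $\cH^*$.
\end{lemma}
\pf By (\ref{fried}), $u_\eps\to u$ in the graph norm for every $u\in D(A)$, so $A$ is antisymmetric. If $u\in D(A^*)$, pairing with test functions shows that $Au\in\cH^*$. \eop

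We can therefore use Proposition 3.2 of \cite{GT}, with no boundary operators:

\medskip
\noindent(LM) {\it If $\varphi$ is convex on $\cH$ and $C^{-1}\|u\|_\cH^2-C\leq\varphi(u)\leq C\|u\|^2_\cH+C$, then $\varphi(u)+\varphi^*(-Au)$ attains its minimum value $0$ on $D(A)$, at a solution of $-Au\in\partial\varphi(u)$.}

\subsection{Uniform subelliptic estimates}
Let $\bX$ satisfy (H) on an open set $U\subset\R^N$ and let $K\subset U$ be compact. H\"ormander's basic estimate \cite[(3.4)]{H} provides $\kappa>0$ and $C$ such that
\begin{equation}\label{sub}
\|u\|_{H^\kappa}\leq C\,\cN,\qquad \cN:=\|u\|_2+\|Xu\|_2+\|G\|_2+\|g\|_2,
\end{equation}
whenever (\ref{weak}) holds with $u,G,g$ supported in $K$. It is stated there for smooth $u$, and (\ref{fried}) removes this restriction. By a {\it compact family} on $U$ we mean a compact set of systems, each of which satisfies (H) on $U$.

\begin{lemma}\label{unif}
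The constants in {\rm(\ref{sub})} can be chosen uniformly over a compact family.
\end{lemma}
\pf Otherwise there are systems $\bX^k$ and functions $u_k$ with $\|u_k\|_{H^{1/k}}>4^k\cN_k$. This property passes to subsequences. Fix an open set $U_1$ with $K\subset U_1\Subset U$. We may assume that $\|\bX^k-\bX^\infty\|_{C^k(U_1)}\leq2^{-k^2}$ for some member $\bX^\infty$ of the family, and that all convex combinations of $\bX^k$ and $\bX^\infty$ satisfy (H) on $U_1$.

Take $\chi,\psi\in C_c^\infty(1,2)$ with $0\leq\chi\leq1$, $\psi\neq0$, and $\chi=1$ on the support of $\psi$. Then
\[
\bX^\infty(x)+\sum_k\chi(2^kt)\big(\bX^k(x)-\bX^\infty(x)\big)
\]
is a smooth system on $U_1\times\R$. It satisfies (H) once we adjoin $X_{m+1}=\partial_t$. Applying (\ref{sub}) for this one system to $u_k(x)\psi(2^kt)$ gives $\|u_k\|_{H^\kappa}\leq C2^k\cN_k$, a contradiction. \eop

Truncations of solutions have sources which are only integrable. The next result deals with them.

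\begin{proposition}\label{L1}
Fix a compact family on $U$ and a compact set $K\subset U$. Consider the relations $X_0w=\dv_XG+g+\mu$, with $\bX$ in the family, all functions supported in $K$, $g\in L^2$ and $\mu\in L^1$. Let $\cN=\|w\|_2+\|Xw\|_2+\|G\|_2+\|g\|_2$.
\begin{enumerate}
\item There are $p>2$ and $C$ such that $\|w\|_p\leq C\cN$ whenever $w\geq0$ and $\mu\leq0$.
\item The functions $w$ for which $\cN+\|\mu\|_1\leq1$ form a precompact subset of $L^1$.
\end{enumerate}
\end{proposition}
\pf Take $\zeta\in C_c^\infty(U)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $K$. Multiply the fields by a fixed cutoff equal to $1$ near the support of $\zeta$, so that they become compactly supported in $\R^N$. Let $L=X_0+\sum_iX_i^*X_i$. Then $Lw=T+\mu$ with $\|T\|_{\cH^*}\leq C\cN$.

For large $\lambda$, (LM) applied to a quadratic $\varphi$ gives $W\in\cH$ with
\[
(L+\lambda)W=T+\lambda w,\qquad \|W\|_\cH\leq C\lambda\cN .
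\]
It has compact support, and $\|\zeta W\|_{H^\kappa}\leq C_\lambda\cN$ by Lemma \ref{unif}. The difference $e=w-W$ satisfies $(L+\lambda)e=\mu$. Apply Lemma \ref{chain} to $e$, with $\Phi$ convex, $\Phi=0$ on $\R_-$ and $\Phi'\leq1$, and integrate. This yields
\[
\lambda\int\Phi'(e)\,e\leq\int\Phi(e)\dv X_0+\int\mu_+ .
\]
Let $\Phi(t)\to t_+$, and argue in the same way with $-e$. For large $\lambda$ we get $\|e_\pm\|_1\leq2\lambda^{-1}\|\mu_\pm\|_1$.

In case 1 it follows that $0\leq w\leq\zeta W$, and we use the Sobolev embedding. In case 2, $w$ lies within $2/\lambda$ in $L^1$ of a precompact set, for every large $\lambda$. \eop

\subsection{Lifting to a nilpotent group}\label{lifting}
Give the weights $d_0=2$ and $d_1=\dots=d_m=1$ to the generators $e_0,\dots,e_m$ of a free Lie algebra. For $s\geq2$, let $\mathfrak g$ be its quotient by the brackets of weight greater than $s$. As a vector space, $\mathfrak g$ is the span of the brackets of weight at most $s$. Let $\G=\R^N$ be the corresponding group in exponential coordinates $y_1,\dots,y_N$, of weights $s_1,\dots,s_N\leq s$. The coordinates along $e_1,\dots,e_m$ are $y'=(y_1,\dots,y_m)$. Put
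\[
\delta_ry=(r^{s_k}y_k)_k,\qquad\|y\|=\max_k|y_k|^{1/s_k},\qquad B_r=\{\|y\|<r\}.
\]
The {\it degree} of a polynomial on $\G$ always means its weighted degree. Let $\bY=(Y_0,\dots,Y_m)$ be the left-invariant fields defined by the generators. They satisfy (H), and $Y_j$ lowers degrees by $d_j$. Moreover $Y_0y'=0$, and $Y_iy_k=\delta_{ik}$ for $1\leq i,k\leq m$.

We need the lifting theorem of Rothschild and Stein \cite{RS} in the form due to Goodman \cite{Go}, and we recall its short proof.

\begin{proposition}\label{lift}
Let $\bX$ satisfy {\rm(H)} near $\bar x\in\R^n$. There are an integer $s$ and, for $x$ near $\bar x$, a submersion $\pi_x$ from a neighborhood of $0\in\G$ into $\R^n$, depending smoothly on $x$ and with $\pi_x(0)=x$, with the following property. For small $r>0$ there is a system $\bX^{x,r}$ on $B_2$ such that
\begin{equation}\label{related}
X^{x,r}_j(f\circ\pi_x\circ\delta_r)=r^{d_j}(X_jf)\circ\pi_x\circ\delta_r
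\end{equation}
for all distributions $f$, and $\bX^{x,r}=\bY+O(r)$ in every $C^l(B_2)$, uniformly in $x$.
\end{proposition}
\pf Let $\iota$ be the Lie homomorphism of the free Lie algebra with $\iota(e_j)=X_j$. Let $\pi_x(y)=\exp(\iota(y))x$ be the time one flow. By (H), this is a submersion near $0$ if $s$ is large.

For smooth $f$, the Taylor series of $f\circ\pi_x$ and $(X_jf)\circ\pi_x$ are $(e^{\iota(y)}f)(x)$ and $(e^{\iota(y)}X_jf)(x)$. The Campbell--Hausdorff formula gives the formal identity
\[
e^ye_j=\tfrac{d}{dt}\big|_{t=0}\,e^{\,y+tY_j(y)+tV_j(y)},
\]
where $V_j(y)$ collects the brackets of weight greater than $s$. Their coefficients contain only monomials of degree at least $s+1-d_j$. The same is therefore true of the Taylor series of $X_j\circ\pi_x-d\pi_xY_j$.

Apply a smooth right inverse of $d\pi_x$ to this difference and add the result to $Y_j$. We obtain a field $\tilde X_j$ with $d\pi_x\tilde X_j=X_j\circ\pi_x$. Define
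\[
X_j^{x,r}(h\circ\delta_r)=r^{d_j}(\tilde X_jh)\circ\delta_r.
\]
The $k$-th coefficient of $X_j^{x,r}-Y_j$ is $O(r^{d_j}r^{s+1-d_j}r^{-s_k})=O(r)$, with all its derivatives. Finally, (\ref{related}) extends from smooth functions to distributions because $\pi_x$ is a submersion. \eop

\section{Oscillation estimates and the equation on the group}
\begin{definition}\rm
Let $\Lambda\geq1$. A map $\fa:\R^m\to\R^m$ is {\it $\Lambda$-monotone} if, for all $\xi,\xi'$,
\[
(\fa(\xi)-\fa(\xi'))\cdot(\xi-\xi')\geq\Lambda^{-1}|\xi-\xi'|^2,\qquad|\fa(\xi)-\fa(\xi')|\leq\Lambda|\xi-\xi'| .
\]
\end{definition}
Suppose $\xi\neq0$, $G\cdot\xi\geq\Lambda^{-1}|\xi|^2$ and $|G|\leq\Lambda|\xi|$. Then $G=M\xi$ for the $\Lambda$-monotone matrix $M=|\xi|^{-2}\big((G\cdot\xi)\,{\rm Id}+G\otimes\xi-\xi\otimes G\big)$. Solutions of monotone equations, and their differences, therefore satisfy equations of the form
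\begin{equation}\label{lin}
X_0w=\dv_X(MXw+F)+g,
\end{equation}
where $M$ is a measurable field of $\Lambda$-monotone matrices. If $\Phi$ is convex, Lemma \ref{chain} shows that $\Phi(w)$ satisfies (\ref{lin}) with new data
\begin{equation}\label{convex}
\tilde F=\Phi'(w)F,\qquad\tilde g\leq\Phi'(w)g+\Phi''(w)\Big(\frac\Lambda2|F|^2-\frac1{2\Lambda}|Xw|^2\Big).
\end{equation}
By the {\it energy estimate} we mean Lemma \ref{chain} for $\Phi(t)=t^2/2$, tested against the square of a cutoff. For a nonnegative unbounded function whose source is bounded above by an $L^2$ function, one first truncates $\Phi''$ and then passes to the limit.

\subsection{Local boundedness}
\begin{lemma}\label{DG}
Fix a compact family on $U$, an open set $U'\Subset U$, and $\Lambda$. There is $\epsilon_0>0$ with the following property. If {\rm(\ref{lin})} holds in $U$ with
\[
|F|\leq\Lambda(1+|w|),\qquad g\leq\Lambda(1+|w|+|Xw|),\qquad\int_Uw_+^2\leq\epsilon_0,
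\]
then $w\leq1$ in $U'$.
\end{lemma}
\pf Take open sets $U\Supset U_0\supset U_1\supset\dots\supset U'$ and cutoffs $\zeta_j\in C_c^\infty(U_j)$, equal to $1$ on $U_{j+1}$, with $|\nabla\zeta_j|\leq C2^j$. Put $k_j=1-2^{-j}$, $w_j=(w-k_j)_+$ and $J_j=\int_{U_j}w_j^2$.

Let $\Phi$ be convex, with $\Phi=0$ below $k_j+2^{-j-2}$, $\Phi'=1$ above $k_{j+1}$, and $\Phi''\leq C2^j$. Then $v=\Phi(w)$ satisfies $w_{j+1}\leq v\leq w_j$. By (\ref{convex}),
\[
|\tilde F|\leq C^{j+1}w_j,\qquad\tilde g\leq C^{j+1}w_j+\Lambda|Xv| .
\]
The energy estimate gives $\int\zeta_j^2|Xv|^2\leq C^{j+1}J_j$. Proposition \ref{L1}.1, applied to $\zeta_j^2v$, then gives $\|\zeta_j^2v\|_p^2\leq C^{j+1}J_j$. By the inequalities of H\"older and Chebyshev,
\[
J_{j+1}\leq\|\zeta_j^2v\|_p^2\;|U_j\cap\{w>k_{j+1}\}|^{1-2/p}\leq C^{j+1}J_j^{\,2-2/p}.
\]
Since $2-2/p>1$, we have $J_j\to0$ if $J_0$ is small. \eop

\subsection{Reduction of the oscillation}
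From here to the end of the section we work on $\G$.

\begin{lemma}\label{reach}
There are $\theta\in(0,\frac14)$ and a nonempty open set $\mathcal O\Subset B_1$ such that $\sup_{B_{2\theta}}v\leq\inf_{\mathcal O}v$ for every bounded $v$ which satisfies $Yv=0$ and $Y_0v\leq0$ in $B_1$.
\end{lemma}
\pf Let $\mathcal R$ be the set of points reached from $0$, within $B_{1/2}$, by finitely many forward arcs of the fields $\pm Y_1,\dots,\pm Y_m$ and $-Y_0$. By Krener's theorem \cite{K}, such a reachable set has nonempty interior whenever the fields satisfy (H). Choose $\mathcal O\Subset{\rm int}\,\mathcal R$. Then choose $\theta$ so that $y^{-1}\mathcal O\subset\mathcal R$ and $yB_{1/2}\subset B_{3/4}$ for $y\in B_{2\theta}$.

If $v$ is smooth on $B_{3/4}$, left invariance gives $v(yz)\geq v(y)$ for $y\in B_{2\theta}$ and $z\in\mathcal R$, which is the claim. In general, average the left translates $v(z\,\cdot)$ against a mollifier in $z$. This preserves the hypotheses on $B_{3/4}$, and we pass to the limit. \eop

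\begin{lemma}\label{growth}
Given $\Lambda$, there are $\eta_0>0$ and a neighborhood $\cU$ of $\bY$ among the systems on $B_1$ with the following property. Let $w\leq1$ satisfy {\rm(\ref{lin})} in $B_1$, with $\bX\in\cU$, $|F|\leq\eta_0$ and $g\leq\eta_0$. If $w\leq0$ on at least half of $\mathcal O$, then $w\leq1-\eta_0$ in $B_\theta$.
\end{lemma}
\pf Suppose there are counterexamples $w_k$ with $\bX^k\to\bY$ and $\eta_k\to0$. On each $U\Subset B_1$, the systems $\bX^k$ with $k$ large form a compact family together with $\bY$. Fix a smooth convex $\chi$ with $\chi=0$ on $\R_-$ and $\chi'=1$ on $[1,\infty)$. Set $\eps_k=\eta_k^{1/2}$, $L_k=\log(1/\eps_k)$, and
\[
v_k=\Phi_k(w_k),\qquad\Phi_k(t)=L_k^{-1}\chi\big(-\log(1-t+\eps_k)\big)\quad(t\leq1).
\]
Then $0\leq v_k\leq1$, and $v_k=0$ on half of $\mathcal O$. Also $\Phi_k'\leq\eps_k^{-1}$ and $L_k(\Phi_k')^2\leq\Phi_k''\leq C\eps_k^{-2}$. By (\ref{convex}), the data of $v_k$ satisfy, uniformly on $B_1$,
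\[
|\tilde F_k|\leq o(1),\qquad\tilde g_k\leq o(1)-\frac{L_k}{2\Lambda}|X^kv_k|^2 .
\]
Testing the equation of $v_k$ against the square of a cutoff gives $\int\zeta^2\tilde g_k\geq-C-C\int\zeta|X^kv_k|$. Hence $X^kv_k\to0$ in $L^2_{\rm loc}$, and $\tilde g_k$ is bounded in $L^1_{\rm loc}$.

By Proposition \ref{L1}.2, a subsequence converges in $L^1_{\rm loc}$, hence in $L^2_{\rm loc}$, to a function $v\geq0$. It satisfies $Yv=0$ and $Y_0v\leq0$, and it vanishes on half of $\mathcal O$. By Lemma \ref{reach}, $v=0$ on $B_{2\theta}$. Lemma \ref{DG} now gives $2v_k\leq1$ on $B_\theta$ for large $k$. But $\Phi_k(1-\eps_k)\to1$. Therefore $w_k\leq1-\eps_k\leq1-\eta_k$ on $B_\theta$, a contradiction. \eop

\begin{proposition}\label{oscil}
Given $\Lambda$, there are $\eta>0$ and a neighborhood $\cU$ of $\bY$ with the following property. Let $w$ be a bounded solution of {\rm(\ref{lin})} in $B_1$, with $\bX\in\cU$, $|F|\leq\sigma$ and $|g|\leq\sigma+K|Xw|^2$, where $\sigma,K$ are constants and $K\osc_{B_1}w\leq\Lambda$. Then
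\[
\osc_{B_\theta}w\leq(1-\eta)\osc_{B_1}w+\sigma/\eta .
\]
\end{proposition}
\pf We may assume that $\sigma<\eta\osc_{B_1}w$. After an affine change of $w$ we have $\inf w=-1$, $\sup w=1$, $K\leq\Lambda/2$ and $\sigma\leq2\eta$. Changing the sign if necessary, $w\leq0$ on half of $\mathcal O$. Take $\Phi(t)=(e^{\Lambda^2t}-1)/(e^{\Lambda^2}-1)$ in (\ref{convex}). The quadratic term is absorbed, so that $|\tilde F|\leq C\eta$ and $\tilde g\leq C\eta$. For small $\eta$, Lemma \ref{growth} gives $\Phi(w)\leq1-\eta_0$ in $B_\theta$, and hence $w\leq1-2\eta$ there. \eop

\subsection{Translation invariant equations}
\begin{proposition}\label{model}
Given $\Lambda$, there is $\beta\in(0,1)$ with the following property. Let $\fa$ be $\Lambda$-monotone, let $R$ be a polynomial, and let $h$ be a bounded solution of
\begin{equation}\label{modeleq}
Y_0h=\dv_Y\fa(Yh)+R\qquad\hbox{in }B_1 .
\end{equation}
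\begin{enumerate}
\item In the Euclidean sense, $\|h\|_{C^{1,\beta}(B_{1/2})}\leq C(\|h\|_\infty+\|R\|_\infty)$.
\item If $\fa$ is linear, then $\|h\|_{C^l(B_{1/2})}\leq C_l(\|h\|_\infty+\|R\|_\infty)$ for every $l$.
\end{enumerate}
The constants depend only on $\G$, $\Lambda$, $l$ and the degree of $R$.
\end{proposition}
\pf Iterate Proposition \ref{oscil} on the sets $yB_r$, which contain Euclidean balls of radius $cr^s$ around $y$. We obtain $\beta\in(0,1)$ such that bounded solutions of $Y_0w=\dv_Y(MYw)+g$ satisfy
\begin{equation}\label{holder}
\|w\|_{C^\beta(U')}\leq C\big(\|w\|_{L^\infty(U)}+\|g\|_{L^\infty(U)}\big)\qquad(U'\Subset U).
\end{equation}
We may assume that $1/\beta$ is not an integer, and that $\|h\|_\infty+\|R\|_\infty=1$. We now follow the difference quotient argument of \cite[Section 5.3]{CC}, shrinking the domain slightly at each step.

For $Z\in\mathfrak g$ put $\Delta_th(y)=h(\exp(tZ)\,y)-h(y)$. Left translations preserve $\bY$. So (\ref{holder}) applies to $h$, and also to $\Delta_th$ with $g=\Delta_tR=O(t)$. In particular $|\Delta_th|\leq C|t|^\beta$. Suppose that $|\Delta_th|\leq C|t|^\gamma$ with $\gamma<1$. Then (\ref{holder}) gives $|\Delta_t^2h|\leq C|t|^{\gamma+\beta}$. Summing the identity $\Delta_{2t}=2\Delta_t+\Delta_t^2$ over dyadic scales, we get
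\[
|\Delta_th|\leq C|t|^{\min(\gamma+\beta,1)}\qquad\hbox{if }\gamma+\beta\neq1 .
\]
After finitely many steps $\Delta_th/t$ is bounded. By (\ref{holder}) it is then bounded in $C^\beta$. Thus $\hat Zh\in C^\beta$, where $\hat Z$ is the right-invariant field defined by $Z$. These fields span every tangent space, which proves 1.

If $\fa$ is linear, $\Delta_th/t$ solves (\ref{modeleq}) with source $\Delta_tR/t$. The energy estimate lets us send $t\to0$. So $\hat Zh$ is a bounded solution with source $\hat ZR$, and 2 follows by induction. \eop

\section{A regularity theorem for general quasilinear equations}
Let $a:\Omega\times\R\times\R^m\to\R^m$ and $b:\Omega\times\R\times\R^m\to\R$ be continuous. We say that they satisfy the {\it natural growth conditions} if for each compact subset of $\Omega\times\R$ there is $\Lambda$ such that, for $(x,z)$ and $(\tilde x,\tilde z)$ in this set and all $\xi$,
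\begin{gather}
a(x,z,\cdot)\hbox{ is $\Lambda$-monotone},\label{S1}\\
|a(x,z,\xi)-a(\tilde x,\tilde z,\xi)|\leq\Lambda\big(|x-\tilde x|+|z-\tilde z|\big)(1+|\xi|),\label{S2}\\
|b(x,z,\xi)|\leq\Lambda(1+|\xi|^2).\label{S3}
\end{gather}
The flux $a$ need not be a gradient in $\xi$.

\begin{theorem}\label{T}
Let $X_0,\dots,X_m$ be smooth vector fields satisfying {\rm(H)} on an open set $\Omega\subset\R^n$. Let $a,b$ satisfy the natural growth conditions, and let $u$ be a weak solution of {\rm(\ref{main})}.
\begin{enumerate}
\item If $u$ is locally bounded, then $u,X_1u,\dots,X_mu$ are locally H\"older continuous.
\item If moreover $a$ and $b$ are $C^\infty$, then $u\in C^\infty(\Omega)$. For $\Omega'\Subset\Omega''\Subset\Omega$, the norm $\|u\|_{C^l(\Omega')}$ is bounded in terms of $l$, these sets, the equation, and $\|u\|_{L^\infty(\Omega'')}$.
\item Local boundedness is automatic if, locally uniformly in $x$ and for all $z$ and $\xi$, {\rm(\ref{S1})} holds together with $|a(x,z,0)|\leq\Lambda(1+|z|)$ and $|b(x,z,\xi)|\leq\Lambda(1+|z|+|\xi|)$.
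\end{enumerate}
\end{theorem}

Each rescaling of (\ref{main}) in the proof will have the form
\begin{equation}\label{pert}
\begin{gathered}
X_0v=\dv_X\big(\fa(Xv)+F\big)+g+R\quad\hbox{in }B_1\subset\G,\\
|v|\leq1,\qquad|F|\leq\sigma(1+|Xv|),\qquad|g|\leq\sigma(1+|Xv|^2).
\end{gathered}
\end{equation}
Here $\fa$ is $\Lambda$-monotone with $\fa(0)=0$, and $R$ is a polynomial of degree at most $D-2$ for a given integer $D\geq1$ (so $R=0$ if $D=1$). No bound on $R$ is assumed. The theorem will follow by iterating the next statement, in which $\beta$ is the exponent of Proposition \ref{model}.

\begin{proposition}\label{step}
Given $\Lambda$, $D$ and $\alpha\in(0,\beta)$, there are $\tau\in(0,\frac12)$, $C_1$, $\sigma>0$ and a neighborhood $\cU$ of $\bY$ with the following property. Let $v$ satisfy {\rm(\ref{pert})} with $\bX\in\cU$. If $D\geq2$, assume also that
\begin{equation}\label{nearlin}
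|\fa(\xi)-M_0\xi|\leq\sigma|\xi|^2\quad\hbox{for some constant matrix $M_0$ and all $\xi$.}
\end{equation}
Then there is a polynomial $H$ of degree at most $D$, with coefficients bounded by $C_1$, such that $|v-H|\leq\tau^{D+\alpha}$ in $B_\tau$.
\end{proposition}

Its proof rests on a compactness lemma.

\begin{lemma}\label{compact}
Let $v_k$ satisfy {\rm(\ref{pert})} with $\Lambda$ and $D$ fixed, $\bX^k\to\bY$ and $\sigma_k\to0$. Along a subsequence, $\fa_k\to\fa$, $R_k\to R$ and $v_k\to h$ locally uniformly. The function $h$ solves {\rm(\ref{modeleq})}, and $\|R\|_\infty\leq C(\G,\Lambda,D)$.
\end{lemma}
\pf Let $m_k=\|R_k\|_{L^\infty(B_1)}$. For large $k$ the energy estimate gives $\int_U|X^kv_k|^2\leq C_U(1+m_k)$ for $U\Subset B_1$. The equation then shows that
\[
\Big|\int R_k\psi\Big|\leq C_\psi\big(1+m_k^{1/2}+\sigma_km_k\big)\qquad\hbox{for }\psi\in C_c^\infty(B_1).
\]
The $R_k$ lie in a space of finite dimension, so $m_k\leq C$ for large $k$. Pass to a subsequence such that $R_k\to R$, $\fa_k\to\fa$ and, weakly in $L^2_{\rm loc}$,
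\[
v_k\rightharpoonup h,\qquad X^kv_k\rightharpoonup Yh,\qquad\fa_k(X^kv_k)\rightharpoonup G .
\]
Since $F_k\to0$ in $L^2_{\rm loc}$ and $g_k\to0$ in $L^1_{\rm loc}$, we have $Y_0h=\dv_YG+R$.

Split $F_k$ into a part bounded by $\sigma_k$ and a part bounded by $\sigma_k|X^kv_k|$. Absorbing the second part in the matrix, we see that $v_k$ satisfies (\ref{lin}) with $2\Lambda$ in place of $\Lambda$. For fixed small $\rho$, the rescaled function $v_k(y\,\delta_\rho(\cdot))$ satisfies such an equation for a system which tends to $\bY$, uniformly in $y\in U$. Proposition \ref{oscil} applies to it, with $\sigma=C\rho$, once $k$ is large. Using it on finitely many scales at a time, we find
\[
\lim_{\rho\to0}\,\limsup_{k\to\infty}\,\sup_{y\in U}\,\osc_{yB_\rho}v_k=0 .
\]
For fixed $\rho$, the averages of $v_k$ over $yB_\rho$ converge uniformly in $y\in U$. Hence $v_k\to h$ locally uniformly.

It remains to identify $G$, which we do by Minty's argument. Write Lemma \ref{chain} with $\Phi(t)=t^2/2$ for $v_k$ and for $h$. All the other terms converge, so $\fa_k(X^kv_k)\cdot X^kv_k\to G\cdot Yh$ in distributions. For any cutoff $\zeta\geq0$ it follows that
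\[
\Lambda^{-1}\int\zeta|X^kv_k-Yh|^2\leq\int\zeta\big(\fa_k(X^kv_k)-\fa_k(Yh)\big)\cdot(X^kv_k-Yh)\to0 .
\]
Therefore $G=\fa(Yh)$. \eop

\noindent{\bf Proof of Proposition \ref{step}:} Let $h$ be any limit given by Lemma \ref{compact}. If $D\geq2$, (\ref{nearlin}) forces the limit $\fa$ to be linear. Let $H$ be the part of degree at most $D$ of the Taylor expansion of $h$ at $0$. By Proposition \ref{model}, its coefficients are bounded by some $C_1$, and $|h-H|\leq C\|y\|^{D+\beta}$ on $B_{1/2}$. The constants depend only on $\G$, $\Lambda$ and $D$. Fix $\tau$ with $C\tau^{D+\beta}\leq\frac12\tau^{D+\alpha}$. If no $\sigma$ and $\cU$ worked for these $\tau$ and $C_1$, a sequence of counterexamples would contradict the uniform convergence in Lemma \ref{compact}. \eop

\noindent{\bf End of Proof of Theorem \ref{T}:} Assertion 3 is Lemma \ref{DG}, applied on relatively compact subsets of $\Omega$ to $\pm u/\lambda$ with $\lambda$ large.

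Assume now that $u$ is locally bounded. Fix $\bar x\in\Omega$ and apply Proposition \ref{lift}. All estimates below are uniform for $x$ near $\bar x$, and they depend on $u$ only through its local bound. Choose $\Lambda$ for a compact neighborhood of the closure of the graph of $u$ near $\bar x$. Put $\tilde u=u\circ\pi_x$ and $\bX^r=\bX^{x,r}$. By (\ref{related}), $u_r=\tilde u\circ\delta_r$ is a weak solution in $B_1$ of
\begin{equation}\label{scaled}
X_0^ru_r=r\dv_{X^r}a\big(\pi_x\delta_r,u_r,r^{-1}X^ru_r\big)+r^2\,b\big(\pi_x\delta_r,u_r,r^{-1}X^ru_r\big).
\end{equation}

\noindent{\bf Step 1: Continuity.} Equation (\ref{scaled}) has the form (\ref{lin}), with $|F|\leq Cr$ and $|g|\leq\Lambda(r^2+|X^ru_r|^2)$. Proposition \ref{oscil}, with a larger constant in place of $\Lambda$, gives for small $r$
\[
\osc_{B_{\theta r}}\tilde u\leq(1-\eta)\osc_{B_r}\tilde u+Cr .
\]
Hence $\osc_{B_r}\tilde u\leq C_0r^\gamma$ for some $\gamma\in(0,1)$ and $C_0\geq1$. The set $\pi_x(B_r)$ contains a Euclidean ball of radius $cr^s$ around $x$, so $u$ is H\"older continuous. Fix $0<\alpha<\min(\beta,\gamma,\frac12)$.

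\medskip
\noindent{\bf Step 2: First order expansion.} Take $\tau,C_1,\sigma,\cU$ from Proposition \ref{step} with $D=1$. For a small $r_0$, to be chosen, put
\[
r_k=r_0\tau^k,\qquad E_k=C_0r_0^\gamma\,\tau^{k(1+\alpha)},\qquad\eps_k=E_k/r_k=\eps_0\tau^{k\alpha}.
\]
Note that $\eps_0\geq1$. We construct functions $\ell_k(y)=c_k+q_k\cdot y'$ such that
\begin{equation}\label{ind1}
|\tilde u-\ell_k|\leq E_k\ \hbox{ in }B_{r_k},\qquad\ell_{k+1}=\ell_k+E_k\,H_k\circ\delta_{1/r_k},
\end{equation}
where $H_k$ has coefficients bounded by $C_1$. We start with $\ell_0=u(x)$.

Suppose that $\ell_0,\dots,\ell_k$ have been found. Then $|q_k|\leq C\eps_0$, where here and in the rest of the induction $C$ is independent of $r_0$ and $k$. Drop the index $k$ and set
\begin{equation}\label{defa}
v=\frac{(\tilde u-\ell)\circ\delta_r}{E},\qquad\fa(\xi)=\frac{a(x,u(x),q+\eps\xi)-a(x,u(x),q)}{\eps}.
\end{equation}
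The map $\fa$ is $\Lambda$-monotone. Since $\bX^r=\bY+O(r)$, we have
\[
r^{-1}X^ru_r=q+O(r|q|)+\eps X^rv,\qquad X_0^r(\ell\circ\delta_r)=O(r^2|q|).
\]
Divide (\ref{scaled}) by $E$, and use (\ref{S1})--(\ref{S3}) and Step 1. We obtain the equation in (\ref{pert}), with $R=0$ and
\[
|F|\leq Cr^\gamma\Big(\frac{1+|q|}{\eps}+|X^rv|\Big),\qquad|g|\leq C\Big(\frac{r(1+|q|^2)}{\eps}+E|X^rv|^2\Big).
\]
Now
\[
\frac{r^\gamma(1+|q|)}\eps\leq Cr_0^\gamma\tau^{k(\gamma-\alpha)},\qquad\frac{r(1+|q|^2)}\eps\leq Cr_0\eps_0\tau^{k(1-\alpha)},\qquad E\leq r_0\eps_0=C_0r_0^\gamma .
\]
All three are at most $Cr_0^\gamma$. So if $r_0$ is small, Proposition \ref{step} applies for every $k$ and provides $H_k$. This proves (\ref{ind1}).

Summing the increments, we find a bounded vector $q_x$ such that
\begin{equation}\label{first}
|\tilde u(y)-u(x)-q_x\cdot y'|\leq C_2\|y\|^{1+\alpha}\qquad\hbox{near }0.
\end{equation}
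Taking $y=te_i$ gives
\[
(q_x)_i=\frac{u(\exp(tX_i)x)-u(x)}{t}+O(|t|^\alpha),\qquad 1\leq i\leq m,
\]
uniformly in $x$. Thus $q_x=Xu(x)$. Moreover $|q_x-q_{\tilde x}|\leq C|x-\tilde x|^{\gamma/s}/|t|+C|t|^\alpha$. Optimizing in $t$ proves assertion 1.

\medskip
\noindent{\bf Step 3: Expansions of every order.} Let $a,b$ be smooth and fix $D\geq2$. Take the corresponding $\tau,C_1,\sigma,\cU$ from Proposition \ref{step}. For a new small $r_0$ put
\[
r_k=r_0\tau^k,\qquad E_k=C_2r_0^{1+\alpha}\,\tau^{k(D+\alpha)},\qquad\eps_k=E_k/r_k\leq\eps_0=C_2r_0^\alpha .
\]
Write $q=q_x$ and $M_0=D_\xi a(x,u(x),q)$. We construct polynomials $P_k$ of degree at most $D$ such that
\begin{equation}\label{ind2}
|\tilde u-P_k|\leq E_k\ \hbox{ in }B_{r_k},\qquad P_{k+1}=P_k+E_k\,H_k\circ\delta_{1/r_k},
\end{equation}
where $H_k$ has coefficients bounded by $C_1$. By (\ref{first}) we can start with $P_0=u(x)+q\cdot y'$.

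Suppose that $P_0,\dots,P_k$ have been found, and write $P=P_k$. Since $\sum_j\tau^{j\alpha}<\infty$,
\begin{equation}\label{Q}
P\circ\delta_{r_0}=u(x)+r_0\,q\cdot y'+E_0Q,
\end{equation}
where $Q$ has degree at most $D$ and coefficients bounded independently of $r_0$ and $k$. With the fields $\tilde X_j$ from the proof of Proposition \ref{lift}, define the smooth residual
\[
\mathcal E=\dv_{\tilde X}a(\pi_x,P,\tilde XP)+b(\pi_x,P,\tilde XP)-\tilde X_0P .
\]
We first estimate it at the scale $r_0$. In every $C^l(B_1)$,
\[
\pi_x\delta_{r_0}=x+O(r_0),\qquad P\circ\delta_{r_0}=u(x)+O(r_0),\qquad(\tilde XP)\circ\delta_{r_0}=q+\eps_0YQ+O(r_0).
\]
The flux evaluated at these arguments is therefore $a(x,u(x),q)+\eps_0M_0YQ+O(\eps_0^2+r_0)$. As $\alpha<\frac12$, we obtain
\[
\frac{r_0^2}{E_0}\,\mathcal E\circ\delta_{r_0}=\dv_Y(M_0YQ)-Y_0Q+O(r_0^\alpha)\qquad\hbox{in every }C^l(B_1).
\]
By Taylor's formula for the last term, the right side is a polynomial of degree at most $D-2$ plus $O(r_0^\alpha\|y\|^{D-1})$. Compose with $\delta_{\tau^k}$ and multiply by $\tau^{k(2-D-\alpha)}$. This gives
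\begin{equation}\label{resid}
\frac{r_k^2}{E_k}\,\mathcal E\circ\delta_{r_k}=R+O\big(r_0^\alpha\tau^{k(1-\alpha)}\big)\quad\hbox{in }B_1,\qquad\deg R\leq D-2 .
\end{equation}

Drop the index $k$. Set $v=(\tilde u-P)\circ\delta_r/E$, and define $\fa$ as in (\ref{defa}). Denote by $(\hat x,\hat z,\hat q)$ the function $(\pi_x,P,\tilde XP)\circ\delta_r$. On $B_1$ it stays within $Cr_0^\alpha$ of $(x,u(x),q)$. By (\ref{scaled}),
\[
X_0^rv=\dv_{X^r}G+g_1+\frac{r^2}{E}\,\mathcal E\circ\delta_r,
\]
where
\begin{align*}
G&=\eps^{-1}\big[a(\hat x,\hat z+Ev,\hat q+\eps X^rv)-a(\hat x,\hat z,\hat q)\big],\\
g_1&=r^2E^{-1}\big[b(\hat x,\hat z+Ev,\hat q+\eps X^rv)-b(\hat x,\hat z,\hat q)\big].
\end{align*}
By (\ref{S2}), deleting $Ev$ changes $G$ by at most $Cr(1+|X^rv|)$. Furthermore, for all $\xi\in\R^m$,
\begin{gather*}
\big|a(\hat x,\hat z,\hat q+\xi)-a(\hat x,\hat z,\hat q)-a(x,u(x),q+\xi)+a(x,u(x),q)\big|\leq Cr_0^\alpha|\xi|,\\
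\big|a(x,u(x),q+\xi)-a(x,u(x),q)-M_0\xi\big|\leq C|\xi|^2,\\
\big|b(\hat x,\hat z+Ev,\hat q+\xi)-b(\hat x,\hat z,\hat q)\big|\leq C(E+|\xi|+|\xi|^2).
\end{gather*}
These follow from smoothness when $|\xi|\leq1$, and from (\ref{S1})--(\ref{S3}) when $|\xi|\geq1$. Consequently
\begin{gather*}
|G-\fa(X^rv)|\leq Cr_0^\alpha(1+|X^rv|),\qquad|\fa(\xi)-M_0\xi|\leq C\eps|\xi|^2,\\
|g_1|\leq C\big(r^2+r|X^rv|+E|X^rv|^2\big).
\end{gather*}
Together with (\ref{resid}), this shows that (\ref{pert}) and (\ref{nearlin}) hold with $Cr_0^\alpha$ in place of $\sigma$, where $C$ is independent of $r_0$ and $k$. If $r_0$ is small, Proposition \ref{step} provides $H_k$ for every $k$. This proves (\ref{ind2}).

\medskip
\noindent{\bf Step 4: Conclusion.} Given $l\geq1$, apply Step 3 with $D=ls$. Now $r_0$ is fixed, and by (\ref{Q}) the coefficients of $P_k$ are bounded uniformly in $k$ and $x$. Let $\psi_x$ be a local right inverse of $\pi_x$ with $\psi_x(x)=0$, depending smoothly on $x$. Then $\|\psi_x(\tilde x)\|\leq C|\tilde x-x|^{1/s}$.

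For small $e\in\R^n$, choose $k$ with $r_k$ comparable to $|e|^{1/s}$ and such that $\psi_x(x+je)\in B_{r_k}$ for $0\leq j\leq l$. At the points $x+je$, the function $u$ differs from the smooth function $P_k\circ\psi_x$ by at most $E_k\leq C|e|^l$. Hence the finite difference of $u$ of order $l$ and step $e$ is $O(|e|^l)$, uniformly near $\bar x$. All directional derivatives of $u$ of order $l$ are therefore bounded there. Since $l$ is arbitrary, assertion 2 follows. \eop

\begin{remark}\rm
The main hypotheses cannot simply be dropped. If the brackets span a space of constant dimension less than $n$, then any bounded function which is constant on the local leaves solves $X_0u=\dv_X\fa(Xu)$. The unbounded function $\log\log(1/|x|)$ is a weak solution of $\Delta u+|\nabla u|^2=0$ near $0\in\R^2$. Without uniform monotonicity, $|x|^{p/(p-1)}$ has constant $p$-Laplacian and is not $C^2$ for $p>2$.
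\end{remark}

\section{Variational resolution of hypoelliptic equations}
We return to (\ref{abstract}) on the torus $\T^n$. Assume that $\dv X_0=0$, so that $A=X_0$ is skew-adjoint on $\cH$ by Lemma \ref{skew}. Let $f\in C^\infty(\T^n)$. Let $j(x,\xi)$ be smooth, with $\Lambda^{-1}\leq D^2_\xi j\leq\Lambda$ and $|D_xD_\xi j|\leq\Lambda(1+|\xi|)$. Define
\[
\varphi_\omega(u)=\int_{\T^n}\Big(j(x,Xu)+\frac\omega2u^2-fu\Big)dx .
\]

\subsection{Stationary equations}
\begin{corollary}\label{stat}
Assume {\rm(H)} and $\omega>0$. Then $I(u)=\varphi_\omega(u)+\varphi_\omega^*(-Au)$ has a unique minimizer $\bar u$ on $D(A)$, and $I(\bar u)=0$. Moreover $\bar u$ is a $C^\infty$ solution of
\[
X_0u+\sum_{i=1}^mX_i^*\,\partial_{\xi_i}j(x,Xu)+\omega u=f .
\]
\end{corollary}
\pf Existence follows from (LM). The zeros of $I$ are the weak solutions, and there is only one by strict monotonicity. The equation has the form (\ref{main}) with $a=D_\xi j$ and $b=f-\omega u+\sum_ia_i\dv X_i$. Apply assertions 3 and 2 of Theorem \ref{T}. \eop

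This covers (\ref{example}) on $\T^3$ for every smooth $a$ with $\Lambda^{-1}\leq a'\leq\Lambda$.

\subsection{Evolution equations}
Let $B$ be the restriction of $A+\partial\varphi_0$ to those $u\in D(A)$ whose image lies in $L^2$. It is monotone, and ${\rm Id}+B$ is onto $L^2$ by (LM). Its domain contains $C^\infty(\T^n)$. It therefore generates a contraction semigroup $(T_t)$ on $L^2(\T^n)$, see \cite{Br}.

\begin{corollary}
Assume that $\partial_t+X_0,X_1,\dots,X_m$ satisfy {\rm(H)} on $\R\times\T^n$.
\begin{enumerate}
\item For every $u_0\in L^2$, the function $(t,x)\mapsto T_tu_0(x)$ is $C^\infty$ on $(0,\infty)\times\T^n$.
\item There are $C,c>0$ such that $\|T_tu_0-T_tv_0\|_2\leq Ce^{-ct}\|u_0-v_0\|_2$ whenever $u_0$ and $v_0$ have the same mean.
\end{enumerate}
\end{corollary}
\pf Orbits starting in the domain of $B$ are weak solutions of an equation of the form (\ref{main}), with drift $\partial_t+X_0$. The difference $w$ of two such orbits has constant mean and satisfies
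\begin{equation}\label{diss}
\|w(t)\|_2^2+2\Lambda^{-1}\int_0^t\|Xw\|_2^2\leq\|w(0)\|_2^2 .
\end{equation}
By density and (\ref{diss}), these facts hold for all data in $L^2$. Assertion 1 then follows from Theorem \ref{T}.

For 2, it suffices to show that $\|w(1)\|_2\leq\varrho\|w(0)\|_2$, with a fixed $\varrho<1$, for all differences of mean zero. Otherwise there are normalized differences $w_k$ with $\|w_k(0)\|_2=1$ and $\|w_k(1)\|_2\to1$. By (\ref{diss}), $Xw_k\to0$ in $L^2((0,1)\times\T^n)$. Since $D_\xi j$ is Lipschitz in $\xi$, we have $(\partial_t+X_0)w_k=\dv_XG_k+g_k$ with $G_k,g_k\to0$ in $L^2$. By (\ref{sub}), a subsequence converges in $L^2_{\rm loc}((0,1)\times\T^n)$. The limit is annihilated by all the fields and their brackets, so it is constant. It has mean zero, so it vanishes. This contradicts $\|w_k(t)\|_2\geq\|w_k(1)\|_2\to1$ for $t\leq1$. \eop

\begin{thebibliography}{99}
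\bibitem{BZ} M. Bramanti, M. Zhu, $L^p$ and Schauder estimates for nonvariational operators structured on H\"ormander vector fields with drift, Anal. PDE 6 (2013).
\bibitem{Br} H. Brezis, {\it Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland (1973).
\bibitem{Caf} L. Caffarelli, Interior a priori estimates for solutions of fully non-linear equations, Ann. of Math. 130 (1989).
\bibitem{CC} L. Caffarelli, X. Cabr\'e, {\it Fully nonlinear elliptic equations}, Amer. Math. Soc. (1995).
\bibitem{C1} L. Capogna, Regularity of quasi-linear equations in the Heisenberg group, Comm. Pure Appl. Math. 50 (1997).
\bibitem{C2} L. Capogna, Regularity for quasilinear equations and 1-quasiconformal maps in Carnot groups, Math. Ann. 313 (1999).
\bibitem{CDG} L. Capogna, D. Danielli, N. Garofalo, An embedding theorem and the Harnack inequality for nonlinear subelliptic equations, Comm. Partial Differential Equations 18 (1993).
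\bibitem{CM} G. Citti, S. Mukherjee, Regularity of quasi-linear equations with H\"ormander vector fields of step two, Adv. Math. 408 (2022).
\bibitem{DH} H. Dietert, J. Hirsch, Regularity for rough hypoelliptic equations, arXiv preprint (2022).
\bibitem{GN} P. Garain, K. Nystr\"om, On regularity and existence of weak solutions to nonlinear Kolmogorov--Fokker--Planck type equations with rough coefficients, Math. Eng. 5 (2023).
\bibitem{G} N. Ghoussoub, Anti-selfdual Lagrangians: Variational resolutions of non self-adjoint equations and dissipative evolutions, arXiv:math/0503571.
\bibitem{GT} N. Ghoussoub, L. Tzou, Anti-selfdual Lagrangians II: Unbounded non self-adjoint operators and evolution equations, arXiv preprint (2005).
\bibitem{GIMV} F. Golse, C. Imbert, C. Mouhot, A. Vasseur, Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation, Ann. Sc. Norm. Super. Pisa 19 (2019).
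\bibitem{Go} R. Goodman, Lifting vector fields to nilpotent Lie groups, J. Math. Pures Appl. 57 (1978).
\bibitem{H} L. H\"ormander, Hypoelliptic second order differential equations, Acta Math. 119 (1967).
\bibitem{K} A. Krener, A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems, SIAM J. Control 12 (1974).
\bibitem{LU} O. Ladyzhenskaya, N. Ural'tseva, {\it Linear and quasilinear elliptic equations}, Academic Press (1968).
\bibitem{PP} A. Pascucci, S. Polidoro, The Moser's iterative method for a class of ultraparabolic equations, Commun. Contemp. Math. 6 (2004).
\bibitem{RS} L. Rothschild, E. Stein, Hypoelliptic differential operators and nilpotent groups, Acta Math. 137 (1976).
\bibitem{S} O. Savin, Small perturbation solutions for elliptic equations, Comm. Partial Differential Equations 32 (2007).
\bibitem{WZ} W. Wang, L. Zhang, The $C^\alpha$ regularity of a class of non-homogeneous ultraparabolic equations, Sci. China Ser. A 52 (2009).
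\bibitem{X} C.-J. Xu, Regularity for quasilinear second-order subelliptic equations, Comm. Pure Appl. Math. 45 (1992).
\bibitem{XZ} C.-J. Xu, C. Zuily, Higher interior regularity for quasilinear subelliptic systems, Calc. Var. Partial Differential Equations 5 (1997).
\end{thebibliography}

\end{document}
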